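\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}
\allowdisplaybreaks

\begin{document}

\title[Area law and logarithmic law for the disordered XY chain]{Area law and logarithmic law for the entanglement of eigenstates in the disordered XY chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

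\begin{abstract}
We determine the entanglement of all eigenstates of the anisotropic XY chain in an i.i.d.\ transversal field with bounded, H\"older continuous distribution, at any strength of the disorder. The answer depends on a single Lyapunov exponent $\kappa$. If $\kappa\neq0$, an area law holds in expectation, uniformly over the eigenstates. If $\kappa=0$, the expected entanglement entropy of $\ell$ consecutive spins in the bulk is $\frac{\log 2}{6}\log\ell+O(1)$, both for the most and for the least entangled eigenstate. This proves a prediction of Refael and Moore for these chains, which include the quantum Ising chain. Eigenfunction correlator localization, the hypothesis of the earlier area law of Abdul-Rahman and Stolz, is shown to hold if and only if $\kappa>0$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: From a Conditional Area Law to a Phase Diagram}

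Small entanglement of highly excited states is a standard signature of many-body localization. The XY chain in random field is one of the few spin models where it can be studied rigorously, see the review \cite{ANSS}. Building on work of Pastur and Slavin \cite{PSl}, Abdul-Rahman and Stolz \cite[Theorem~1.1]{AS} proved an area law in expectation for all of its eigenstates. Their main hypothesis is that the effective one-particle Hamiltonian $M$ satisfies, uniformly in the length of the chain,
\begin{equation}\label{ecloc}
\E\Big(\sup_{|g|\le1}\|g(M)_{jk}\|\Big)\le \frac{C}{1+|j-k|^{\beta}}\quad\text{for some }\beta>2 .
\end{equation}

For the isotropic chain, (\ref{ecloc}) is a familiar property of the Anderson model. For the anisotropic chain it has been verified at large disorder \cite{ESS} and for fields which open a spectral gap of $M$ at zero \cite{CS}. Chapman and Stolz \cite{CS} also proved localization at all non-zero energies. Whether zero energy can be included was left open in \cite{CS} and \cite[Section~1.3]{AS}.

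There is a physical reason for the difficulty. The anisotropic chain has a quantum phase transition which is located at zero one-particle energy. Fisher's renormalization group \cite{Fisher} describes the transition by an infinite-randomness fixed point. From this description Refael and Moore \cite{RM} predicted that the mean ground state entanglement of $\ell$ spins grows like $\frac{\log2}{6}\log\ell$ at the critical point. Huang and Moore \cite{HM} extended the argument to excited states. These derivations are not rigorous, and we know of no earlier proof of this law.

Here we remove the localization hypothesis and treat all anisotropies and all strengths of the disorder. The area law holds everywhere except at the critical point. At that point the law of Refael and Moore holds, with bounded error, for all eigenstates simultaneously.

\subsection{The Main Results}

Let $\Lambda=\{1,\ldots,n\}$. On $\bigotimes_{j\in\Lambda}\C^2$ we study
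\begin{equation}
H=-\mu\sum_{j=1}^{n-1}\big[(1+\gamma)\sigma_j^X\sigma_{j+1}^X+(1-\gamma)\sigma_j^Y\sigma_{j+1}^Y\big]-\sum_{j=1}^n\nu_j\sigma_j^Z ,
\end{equation}
with real constants $\mu\ne0$ and $\gamma\neq0$. Throughout, the $\nu_j$ are bounded i.i.d.\ random variables such that, for some $\vartheta\in(0,1]$,
\begin{equation}\label{holder}
\PP(x\le\nu_1\le x+\delta)\le C\delta^{\vartheta}\quad\text{for all }x\in\R,\ \delta>0 .
\end{equation}
Any bounded, compactly supported density is allowed. The effective Hamiltonian $M$ is the symmetric block Jacobi matrix with
\[
M_{jj}=-\nu_j\sigma^Z,\qquad M_{j,j+1}=\mu\begin{pmatrix}1&\gamma\\-\gamma&-1\end{pmatrix}.
\]
Set
\begin{equation}\label{kappa}
\omega_j=\frac{-\nu_j}{\mu(1+|\gamma|)},\qquad b=\frac{1-|\gamma|}{1+|\gamma|}\in(-1,1),\qquad T_j=\begin{pmatrix}\omega_j&-b\\1&0\end{pmatrix},
\end{equation}
and let $\kappa=\lim_{L\to\infty}L^{-1}\E\log\|T_L\cdots T_1\|$ be the top Lyapunov exponent.

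Fix a subchain $\Lambda_1=\{r,\ldots,r+\ell-1\}\subset\Lambda$. For a unit vector $\psi$, let $\cE(\psi)$ be the von Neumann entropy of the reduction of $|\psi\rangle\langle\psi|$ to $\Lambda_1$. Logarithms are natural. The two ends of $\Lambda_1$ come with the length scales
\[
\ell_-=\min(\ell,r),\qquad \ell_+=\min(\ell,\,n-r-\ell+2).
\]
Below, $\sup_\psi$ runs over the normalized eigenvectors of $H$. The constants $C<\infty$ and $c>0$ depend only on $\mu$, $\gamma$ and the distribution of $\nu_1$, and never on $n$, $r$ or $\ell$.

\begin{thm}\label{main}
{\rm(a)} If $\kappa\ne0$, then $\E\big(\sup_\psi\cE(\psi)\big)\le C$.

{\rm(b)} If $\kappa=0$, then there is an integer-valued random variable $\cN$ such that
\begin{equation}\label{loglaw}
\E\Big(\sup_\psi\Big|\cE(\psi)-\frac{\log2}{2}\,\cN\Big|\Big)\le C
\quad\text{and}\quad
\Big|\E\cN-\frac16\log(\ell_-\ell_+)\Big|\le C .
\end{equation}
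Moreover, uniformly in $n$, $r$ and $\ell$,
\begin{equation}\label{lln}
\E\Big(\sup_\psi\Big|\frac{\cE(\psi)}{\log(\ell_-\ell_+)}-\frac{\log2}{12}\Big|\Big)\to0\quad\text{as }\ell_-\ell_+\to\infty .
\end{equation}
\end{thm}

In particular, if $\kappa=0$ and $\Lambda_1$ has at least $\ell$ spins on either side, then both $\E\sup_\psi\cE(\psi)$ and $\E\inf_\psi\cE(\psi)$ equal $\frac{\log2}{6}\log\ell+O(1)$. For a half chain the coefficient is $\frac{\log 2}{12}$. The variable $\cN$ does not depend on the eigenstate. It counts the one-particle modes which have one Majorana component inside $\Lambda_1$ and the other outside.

Our second result settles the question about (\ref{ecloc}).

\begin{thm}\label{correlators}
Let $\mathcal Q_{jk}$ denote the left hand side of (\ref{ecloc}).

{\rm(a)} If $\kappa>0$, then $\mathcal Q_{jk}\le Ce^{-c|j-k|}$.

{\rm(b)} If $\kappa<0$, then $\mathcal Q_{jk}\le Ce^{-c\min(|j-k|,\,n-|j-k|)}$, but $\mathcal Q_{1n}\ge c$ for all $n$.

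{\rm(c)} If $\kappa=0$, then (\ref{ecloc}) fails for every $\beta>2$.
\end{thm}

Thus (\ref{ecloc}) is false in the whole region $\kappa<0$, although the area law is true there. The obstruction is Kitaev's mode \cite{Kitaev}, which is shared by the two ends of the chain.

\subsection{Applications}

(i) For the Ising chain, $|\gamma|=1$, we have $\kappa=\E\log|\nu_1/(2\mu)|$. If $\nu_1$ is uniform on $[-w,w]$, the logarithmic law holds for $w=2e|\mu|$ and the area law for every other $w>0$.

(ii) For $0<|\gamma|<1$, a diagonal change of basis in (\ref{kappa}) gives $\kappa=\kappa_A-\artanh|\gamma|$. Here $\kappa_A$ is the zero energy Lyapunov exponent of the Anderson model with potential $\nu_j/(\mu\sqrt{1-\gamma^2})$. The condition $\kappa=0$ is the phase boundary found in the physics literature, e.g.\ \cite{DSV}. The isotropic chain, treated in \cite{AS}, always has $\kappa=\kappa_A>0$.

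(iii) For $\kappa>0$, Theorem~\ref{correlators}(a) verifies the assumption made in the results collected in \cite{ANSS}. Among these are the zero-velocity Lieb--Robinson bound of \cite{HSS} and the exponential clustering of all eigenstates from \cite{SW}.

Our proofs do not cover distributions with atoms, or random couplings. Non-triviality of the distribution alone cannot replace (\ref{holder}). Indeed, for $\gamma=1$ and $\nu_j=\pm1$, spin flips turn $H$ into the chain in constant field, which has no localization at all.

\subsection{Notes on Content and Related Work}

Section~\ref{sec:red} shows that the entanglement of every eigenstate is determined, up to a trace norm error, by the location of the singular vectors of a tridiagonal matrix $S$. Section~\ref{sec:det} studies the determinants of $S$, whose logarithms behave like a random walk with drift $\kappa$. In Section~\ref{sec:loc} we prove localization at energies near $e^{-h}$, on the length scale $h$ if $\kappa\neq0$ and $h^2$ if $\kappa=0$. This yields the area law in Section~\ref{sec:area}. Section~\ref{sec:crit} treats $\kappa=0$. There the exterior powers of $S^{-1}$ are compared with a variational problem for Brownian motion. Two technical ingredients are deferred to the appendices.

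From \cite{AS} we take the entropy formula, and from \cite{CS} localization away from zero energy. Section~\ref{sec:loc} uses the fractional moment method \cite{AM}. Averaging of determinants as a substitute for monotonicity was used in \cite{ETV,ESS}. Localization away from zero for related chiral models is proven in \cite{Shapiro}.

The link between small eigenvalues and extrema of a random walk goes back to \cite{Fisher,LMF}. It was made rigorous for Sinai's walk by Bovier and Faggionato \cite{BF}, and is used for the random hopping model by Markovic and Schulz-Baldes \cite{MSB}. Fisher's fixed point was obtained for a classical Ising chain, by means of reflected processes, in \cite{CGH}. The rate $1/3$ in Lemma~\ref{lem:BM}(b) is the rate of sign changes found in \cite{LMF} and proven by Cheliotis \cite{Che}. We include a short derivation in the form that we need.

Rigorous area laws for disordered free fermions \cite{PSl,EPS} are surveyed in \cite{PSh}. The closest rigorous result on a violation of the area law under disorder is the logarithmic lower bound of M\"uller, Pastur and Schulte \cite{MPS} for the random dimer model.

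\section{Reduction of $H$ to a Tridiagonal Matrix}\label{sec:red}

We extend the i.i.d.\ sequence $\omega_j$ to $j\in\Z$ and set
\[
(Sv)(j)=b\,v(j-1)+\omega_jv(j)+v(j+1).
\]
For a finite interval $I\subset\Z$, let $S_I$ be the restriction of $S$ to $I$, and let
\[
D_I=\begin{pmatrix}0&S_I\\S_I^t&0\end{pmatrix}\quad\text{on }\ell^2(I;\C^2),\qquad G_I(z)=(D_I-z)^{-1}.
\]
This is a block Jacobi matrix with diagonal blocks $\omega_j\sigma^X$ and upper off-diagonal blocks $\tau=\left(\begin{smallmatrix}0&1\\b&0\end{smallmatrix}\right)$. Its norm is at most a constant $E_0$. Conjugating every block of $M$ by one fixed orthogonal matrix turns $M$ into $\mu(1+|\gamma|)D_\Lambda$. For $\gamma>0$ this matrix is $2^{-1/2}\left(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\right)$, and for $\gamma<0$ one also exchanges the two components. We may therefore work with $D_\Lambda$. Its distribution is invariant under reflection of $\Lambda$ combined with an exchange of the components.

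Write $S_\Lambda=\sum_k\lambda_ku_kv_k^t$ for the singular value decomposition, with $\lambda_1\le\lambda_2\le\ldots$. We call $k$ a \emph{mode} of $\Lambda$. The vectors $(u_k,\pm v_k)/\sqrt2$ are eigenvectors of $D_\Lambda$ with eigenvalues $\pm\lambda_k$, and we set $\phi_k=(u_k,v_k)/\sqrt2$. By $1_I$ we denote the projection onto the sites of $I$, by $\|\cdot\|_1$ the trace norm, and by $\sigma_m(\cdot)$ the $m$-th largest singular value.

By \cite[Proposition~A.1]{AS}, the discriminant of the characteristic polynomial of $H$ is a non-zero polynomial in the $\nu_j$. Their distribution has no atoms, so $H$ almost surely has simple spectrum. In this case \cite[Lemmas~3.2, 3.3 and Theorem~3.4]{AS} give, for each eigenvector $\psi$,
\begin{equation}\label{entropy}
\cE(\psi)=-\tr\big(P\Gamma P\log(P\Gamma P)\big),\qquad P=1_{\Lambda_1},
\end{equation}
where $\Gamma$ is a spectral projection of $D_\Lambda$ which contains exactly one eigenvalue of each pair $\pm\lambda_k$. Hence $g=2\Gamma-1$ is a self-adjoint unitary which exchanges $(u_k,0)$ and $\pm(0,v_k)$.

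\begin{lem}\label{lem:entropy}
Choose any $\tilde p_k,\tilde q_k\in\{0,1\}$, and let
\[
\tilde P=\Big(\sum_k\tilde p_ku_ku_k^t\Big)\oplus\Big(\sum_k\tilde q_kv_kv_k^t\Big),\qquad\cN=\sum_k|\tilde p_k-\tilde q_k| .
\]
Then every eigenvector $\psi$ satisfies
\[
\cE(\psi)\le\tfrac12\|P^\perp gP\|_1\quad\text{and}\quad\big|\cE(\psi)-\tfrac{\log2}{2}\cN\big|\le\|P-\tilde P\|_1 .
\]
\end{lem}

\begin{proof}
The spectrum of $PgP$ is symmetric about zero, and $(PgP)^2=P-|P^\perp gP|^2$. Thus (\ref{entropy}) reads $\cE(\psi)=\frac12\sum_m\varphi(\sigma_m(P^\perp gP))$, where $\varphi(x)$ is the entropy of the probability vector $\frac12(1\pm\sqrt{1-x^2})$. We have $\varphi(0)=0$ and $\varphi(1)=\log2$. If $\sqrt{1-x^2}=\tanh y$, then $\varphi'(x)=y/\sinh y\in[0,1]$. This gives the first claim.

The operator $\tilde P^\perp g\tilde P$ is a partial isometry of rank $\cN$. It differs from $P^\perp gP$ by at most $2\|P-\tilde P\|_1$ in trace norm. Mirsky's inequality $\sum_m|\sigma_m(A)-\sigma_m(A')|\le\|A-A'\|_1$ now gives the second claim.
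\end{proof}

\section{Determinants at Zero Energy}\label{sec:det}

Fix $s\in(0,\vartheta/2)$. By (\ref{holder}), $\E|\omega_1-z|^{-2s}\le C(1+|z|)^{-2s}$ for all $z\in\C$. Let $f$ be a polynomial in at most five of the $\omega_j$, of degree at most two in each, and let $\|f\|$ be the largest modulus of its coefficients. Then
\begin{equation}\label{poly}
\E|f|^{-s}\le C\|f\|^{-s}.
\end{equation}
For one variable this follows by factoring $f$ and using the Cauchy--Schwarz inequality. In general one integrates one variable at a time, always keeping the coefficient in which $\|f\|$ is attained.

For $j\le k$ let $X(j,k)=\log|\det S_{(j,k]}|$, where the empty determinant is $1$. We use two elementary identities. First, for $I=(i,l]$ and $j\le k$ in $I$,
\begin{equation}\label{inverse}
(S_I^{-1})_{jk}=(-1)^{k-j}\frac{\det S_{(i,j-1]}\det S_{(k,l]}}{\det S_I},\qquad (S_I^{-1})_{kj}=b^{k-j}(S_I^{-1})_{jk}.
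\end{equation}
Second, for any sequence $v$ and $k\ge j+2$, with signs that do not depend on $v$,
\begin{equation}\label{forward}
v(k)=\pm\det S_{(j,k-1]}\,v(j+1)\pm b\det S_{(j+1,k-1]}\,v(j)+\sum_{j<i<k}\pm\det S_{(i,k-1]}\,(Sv)(i).
\end{equation}
The reflected form of (\ref{forward}) applies to $S^t$.

\begin{lem}\label{lem:det}
{\rm(a)} $\E\exp\big(s|X(j,l)-X(j,k)-X(k,l)|\big)\le C$ for $j\le k\le l$.

{\rm(b)} $|\E X(0,L)-\kappa L|\le C$, and $\E e^{t(X(0,L)-\kappa L)}\le Ce^{Ct^2L}$ for $|t|\le s/2$.

{\rm(c)} $\Var X(0,L)=\varsigma^2L+O(\sqrt L)$ for some $\varsigma>0$.
\end{lem}

\begin{proof}
(a) For $j<k<l$,
\[
\frac{\det S_{(j,l]}}{\det S_{(j,k]}\det S_{(k,l]}}=1-\frac{b}{(\omega_k-z)(\omega_{k+1}-z')},
\]
where $z,z'$ do not depend on $\omega_k,\omega_{k+1}$. The reciprocal is $1+b/((\omega_k-z)(\omega_{k+1}-z')-b)$. Both denominators have a coefficient equal to one, so (\ref{poly}) applies.

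(b) By (a), $\E X(0,L)$ is additive in $L$ up to a bounded error. It therefore stays within a bounded distance of a linear function. The entries of $T_L\cdots T_1$ are $\det S_{(0,L]}$, $\det S_{(0,L-1]}$, $-b\det S_{(1,L]}$ and $-b\det S_{(1,L-1]}$. Hence, by (a),
\begin{equation}\label{normdet}
\E\big|\log\|T_L\cdots T_1\|-X(0,L)\big|\le C ,
\end{equation}
and the slope is $\kappa$.

As a function of $\omega_j$ alone, $X(0,L)$ is $\log|\omega_j-z|$ plus a constant. Let $Y_j$ be $X(0,L)$ minus its average over $\omega_j$. The average of $e^{s|Y_j|}$ over $\omega_j$ is bounded uniformly in $z$. By Jensen's inequality, the martingale differences $\E(Y_j\,|\,\omega_1,\ldots,\omega_j)$ have bounded conditional exponential moments. Their conditional Laplace transforms are thus at most $e^{Ct^2}$ for $|t|\le s/2$.

(c) For $b=0$, $X(0,L)$ is a sum of non-constant i.i.d.\ variables. Let $b\neq0$. The group generated by the possible values of $T_1$ contains non-trivial upper and lower unipotent matrices, namely $TT'^{-1}$ and $T'^{-1}T$. So it is strongly irreducible and unbounded in $PGL_2(\R)$. Under these conditions $L^{-1/2}(\log\|T_L\cdots T_1\|-\kappa L)$ converges in distribution to a centered Gaussian of variance $\varsigma^2>0$, see \cite[Theorem~1.1]{BQ}. By (\ref{normdet}) and (b), $d_L:=(\Var X(0,L)/L)^{1/2}\to\varsigma$. By (a), $|d_{2L}-d_L|\le CL^{-1/2}$. Summing along $L,2L,4L,\ldots$ proves (c).
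\end{proof}

Suppose $\kappa\ne0$. Lemma~\ref{lem:det}, (\ref{inverse}) and H\"older's inequality provide $t_1\in(0,1)$ such that
\begin{equation}\label{decay}
\begin{aligned}
\E e^{t_1X(j,k)}&\le Ce^{-t_1|\kappa||j-k|/2}&&\text{if }\kappa<0,\\
\E|(S_I^{-1})_{jk}|^{t_1}&\le Ce^{-t_1|\kappa||j-k|/2}&&\text{if }\kappa>0 .
\end{aligned}
\end{equation}
For $\kappa=0$ we use instead a coupling with Brownian motion.

\begin{lem}\label{lem:coupling}
Let $\kappa=0$. On an extension of the probability space there is a two-sided Brownian motion $B$ of variance $\varsigma^2$, with $B(0)=0$, such that for every $N\ge1$,
\[
\PP\Big(\max_{-N\le j\le k\le N}|X(j,k)-B(k)+B(j)|>N^{0.47}\Big)\le CN^{-1/20}.
\]
\end{lem}

\begin{proof}
We construct the two halves of $B$ independently. By Lemma~\ref{lem:det}(a) it is enough to prove the bound with $N^{0.465}$ for $0\le j\le k\le N$.

Let $n_i=i^4$ and $l_i=n_i-n_{i-1}$, and let $Y_i$ be $X(n_{i-1},n_i)$ minus its mean. The $Y_i$ are independent, and $\E Y_i^4\le Cl_i^2$. Skorokhod's embedding \cite[Chapter~14]{Kal} gives $Y_1+\ldots+Y_i=B(\tau_i)$. The increments $\tau_i-\tau_{i-1}$ are independent, with mean $l_i+O(\sqrt{l_i})$ and second moment $O(l_i^2)$. Only $i\le N^{1/4}+1$ matter, and for these $\sum l_i^2\le CN^{7/4}$. By Kolmogorov's inequality, $\max_i|\tau_i-n_i|\le N^{0.9}$ outside an event of probability $CN^{-1/20}$.

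The following hold outside an event whose probability decays faster than any power of $N$:
\begin{itemize}
\item $B$ oscillates by at most $N^{0.46}$ on all subintervals of $[0,2N]$ of length $N^{0.9}$;
\item $|X(j,k)|\le N^{0.4}$ whenever $(j,k]$ lies in a single block $(n_{i-1},n_i]$;
\item all errors in Lemma~\ref{lem:det}(a) with indices in $[0,2N]$ are at most $\log^2N$.
\end{itemize}
Splitting $(j,k]$ into $O(N^{1/4})$ full blocks and two partial blocks completes the proof.
\end{proof}

From now on $h$ ranges over the \emph{levels} $h_0,2h_0,4h_0,\ldots$, where $h_0$ is a sufficiently large constant. An interval $I$ is called \emph{$h$-opaque} if it contains a site $x$, at distance at least $5$ from both ends, with the following property. If $|E|\le e^{-h}$ and $(D_I\phi)(j)=E\phi(j)$ at all interior sites $j$ of $I$, then $|\phi(x)|\le e^{-30h}\|\phi\|$. An interval which contains an $h$-opaque interval is $h$-opaque.

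\begin{lem}\label{lem:opaque}
There are lengths $L(h)\geq5$ such that an interval of length $L(h)$ fails to be $h$-opaque with probability at most $\pi_h$. If $\kappa\ne0$, then $L(h)\le Ch$ and $\pi_h=e^{-ch}$. If $\kappa=0$, then $L(h)\le Ch^2$ and $\pi_h=1/100$.
\end{lem}

\begin{proof}
Let $0<\beta\le C$, $\beta R\ge31h$ and $R\le Ch^2$. Consider the two conditions
\begin{align}
X(j,k)&\le h/2-\beta(k-j)&&\text{for }0\le j\le k\le2R,\label{cond1}\\
|(S_{[1,2R-1]}^{-1})_{jk}|&\le e^{h/2-\beta|j-k|}&&\text{for }0<j,k<2R.\label{cond2}
\end{align}
Each of them makes $[0,2R]$ opaque. To see this, let $\phi=(u,v)$ satisfy $Sv=Eu$ and $S^tu=Ev$ in the interior. Solve for $v$ and $u$, by (\ref{forward}) and its reflection under (\ref{cond1}), and by inverting $S_{[1,2R-1]}$ under (\ref{cond2}). With $w_k=e^{-\beta\min(k,2R-k)}$ we obtain
\[
|\phi(k)|\le Ce^{h/2}\Big(w_k\|\phi\|+|E|\sum_je^{-\beta|j-k|}|\phi(j)|\Big).
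\]
Since $e^{-\beta|j-k|}w_j\le w_k$ and $CRe^{-h/2}\le1/2$, it follows that $\max_k|\phi(k)|/w_k\le Ce^{h/2}\|\phi\|$. Hence $|\phi(R)|\le e^{-30h}\|\phi\|$.

For $\kappa\neq0$ take $\beta=|\kappa|/2$ and $R=\lceil31h/\beta\rceil$. By (\ref{decay}), one of the two conditions holds outside an event of probability $CR^2e^{-t_1h/2}$.

For $\kappa=0$ take $\beta=31/h$ and $R=\lceil h^2\rceil$. By Brownian scaling, the event that $|B(x)+\beta x|\le h/8$ on $[0,2R]$ has probability bounded below. By Lemma~\ref{lem:coupling}, so does (\ref{cond1}). Now let $L(h)$ be a large enough constant multiple of $2R+1$.
\end{proof}

\section{Localization Bounds at Small Energies}\label{sec:loc}

\subsection{From Green functions to correlators}

We write $\E_\Omega$ for the average over the $\omega_j$ with $j\in\Omega$. The following bound is proven in Appendix~\ref{app:A}. What matters is that it deteriorates only polynomially as $z\to0$.

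\begin{lem}\label{lem:apriori}
If $\Omega\subset I$ consists of five consecutive sites and $0<|z|\le E_0+1$, then almost surely $\E_\Omega\|1_\Omega G_I(z)1_\Omega\|^s\le C|z|^{-2s}$.
\end{lem}

Set $t=s/4$, and let $e^{-2h}\le E\le E_0$. The number $\tr1_x\chi_{[E-\delta,E+\delta]}(D_I)$ is at most $2$, and also at most $4\delta\|G_I(x,x;E+i\delta)\|$. Hence
\begin{equation}\label{wegner}
\E_\Omega\tr1_x\chi_{[E-\delta,E+\delta]}(D_I)\le C(e^{4h}\delta)^s\quad\text{for }x\in\Omega,\ \delta>0 .
\end{equation}
For $|I|\ge5$, summing over $x$ gives $\PP(\|G_I(E)\|\ge1/\delta)\le C|I|(e^{4h}\delta)^s$, and so
\begin{equation}\label{norm}
\E\|G_I(E)\|^{2t}\le C|I|^{1/2}e^{8th}.
\end{equation}

Let $\zeta_I(E)$ be the Hilbert--Schmidt norm of the corner block $G_I(\min I,\max I;E)$. An \emph{$(m,L)$-chain} is an interval $J$ made of $m$ \emph{cells} $I_1,\ldots,I_m$ of length $L\ge5$, with five sites between neighboring cells. Write $J=I_1\cup\Omega\cup J'$. Two applications of the resolvent identity give $\zeta_J\le C\zeta_{I_1}\|1_\Omega G_J1_\Omega\|\zeta_{J'}$. Only the middle factor depends on the variables in $\Omega$. Lemma~\ref{lem:apriori} and induction yield
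\begin{equation}\label{chain}
\E\big(\zeta_J(E)^t\,\big|\,\omega_j:\ j\in I_1\cup\ldots\cup I_m\big)\le(C_1e^{4th})^m\prod_{i=1}^m\zeta_{I_i}(E)^t .
\end{equation}

For a set $\cI$ of positive energies and intervals $I,I'\subset\Lambda$, define
\[
Q_\cI(I,I')=\sum_{k:\,\lambda_k\in\cI}\|1_I\phi_k\|\,\|1_{I'}\phi_k\| .
\]

\begin{lem}\label{lem:corr}
Let $I,I'\subset\Lambda$ have length at most $L$ and distance at least $3mL$. Let $J_\pm\subset\Z$ be the two $(m,L)$-chains adjacent to $I'$, and let $\cO$ be an event determined by the variables in $J_-\cup J_+$. Suppose that $\E(1_\cO\zeta_{J_\pm}(E)^t)\le\epsilon^{2t}<1$ for all $E$ in an interval $\cI\subset[e^{-2h},E_0]$. Then
\[
\E\big(1_\cO Q_\cI(I,I')\big)\le C(mL)^2e^{2h}\epsilon^{st/2}.
\]
\end{lem}

\begin{proof}
Let $\Lambda'=\Lambda\cap(J_-\cup I'\cup J_+)$. Let $\cB$ be the set of $E\in\cI$ at which $\|G_{\Lambda'}(E)\|>\epsilon^{-1/2}$, or at which one of $G_{J_\pm}(E)$ does not exist or has $\zeta_{J_\pm}(E)>\epsilon$. The functions $\zeta_{J_\pm}^2$ are rational of degree $O(mL)$, so $\cB$ is a union of at most $CmL$ intervals. Its Lebesgue measure satisfies $\E(1_\cO|\cB|)\le CmL\epsilon^t$.

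Every $x\in I$ lies in a set $\Omega\subset\Lambda$ of five consecutive sites on which neither $\cB$ nor $\cO$ depends. Thus (\ref{wegner}) gives
\[
\E\big(1_\cO\tr1_I\chi_\cB(D_\Lambda)\big)\le CmL^2\big(e^{4h}mL\epsilon^t\big)^s .
\]
By the Cauchy--Schwarz inequality, the modes with $\lambda_k\in\cB$ contribute at most $(2L\tr1_I\chi_\cB(D_\Lambda))^{1/2}$ to $Q_\cI(I,I')$.

Now let $\lambda_k\in\cI\setminus\cB$, and let $x_\pm$ be the outer neighbors of $\Lambda'$. We express $\phi_k$ on $\Lambda'$ through its values at $x_\pm$, and then decouple $J_\pm$ from $I'$. This gives
\[
\|1_{I'}\phi_k\|\le\|G_{\Lambda'}(\lambda_k)\|\sum_\pm\zeta_{J_\pm}(\lambda_k)|\phi_k(x_\pm)|\le\epsilon^{1/2}\sum_\pm|\phi_k(x_\pm)| ,
\]
where a term is absent if $x_\pm\notin\Lambda$. These modes therefore contribute at most $C(L\epsilon)^{1/2}$.
\end{proof}

\subsection{Energy shells}

Let $\cI_h=[e^{-2h},e^{-h})$. As $h$ runs over the levels, these shells cover $(0,e^{-h_0})$.

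\begin{proposition}\label{prop:shell}
There is a constant $m_1$ with the following property. If $m\ge m_1$, and $I,I'\subset\Lambda$ have length at most $L(h)$ and distance at least $3mL(h)$, then
\[
\PP\big(Q_{\cI_h}(I,I')>e^{-chm}\big)\le e^{-chm}+2(4\pi_h)^{m/2}.
\]
\end{proposition}

\begin{proof}
Let $L=L(h)$ and $E\in\cI_h$. By (\ref{norm}), a cell $[1,L]$ has $\E\zeta_{[1,L]}^t\le e^{5th}$. Suppose that the cell is opaque at the site $x$. The columns of $G_{[1,L]}(\cdot,L)$ solve the eigenvalue equation in the interior, and
\[
G_{[1,L]}(1,L)=-G_{[1,x-1]}(1,x-1)\,\tau\,G_{[1,L]}(x,L).
\]
Hence $\zeta_{[1,L]}\le Ce^{-30h}\|G_{[1,L]}\|\max_{5\le y<L}\|G_{[1,y]}\|$. By (\ref{norm}) and the Cauchy--Schwarz inequality, $\E(\zeta_{[1,L]}^t;\,\text{opaque})\le e^{-21th}$.

Let $\cO$ be the event that each of the chains $J_\pm$ has at least $m/2$ opaque cells. Then $\PP(\cO^c)\le2(4\pi_h)^{m/2}$. Summing over the possible sets of opaque cells in (\ref{chain}), we get
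\[
\E\big(1_\cO\zeta_{J_\pm}^t\big)\le2^m(C_1e^{4th})^me^{(5-21)thm/2}\le e^{-2thm}.
\]
Now apply Lemma~\ref{lem:corr} with $\epsilon=e^{-hm}$, followed by Markov's inequality.
\end{proof}

\begin{proposition}\label{prop:high}
$\E\,Q_{[e^{-h_0},E_0]}(\{x\},\{y\})\le Ce^{-c|x-y|}$ for all $x,y\in\Lambda$.
\end{proposition}

\begin{proof}
Fix $E\in[e^{-h_0},E_0]$. We claim that
\begin{equation}\label{initial}
\PP\big(\zeta_{[1,L]}(E)>L^{-p}\big)=O(L^{-p})\quad\text{for every }p .
\end{equation}
Together with (\ref{norm}) this gives an $L$ for which $C_1e^{4th_0}\,\E\zeta_{[1,L]}(E)^t<1/2$. The inequality persists in a neighborhood of $E$, since (\ref{norm}) provides uniform integrability. In that neighborhood (\ref{chain}) gives $\E\zeta_J^t\le2^{-m}$ for all $(m,L)$-chains. Lemma~\ref{lem:corr} and compactness then prove the proposition.

To prove (\ref{initial}), first let $b\neq0$. By \cite[Theorem~2.1 and the remark after it]{CS}, for every compact interval $\mathcal J\subset\R\setminus\{0\}$ there are $C,c>0$ such that
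\[
\E\Big(\sup_{|g|\le1}\|(g\chi_{\mathcal J})(D_{[1,L]})_{1L}\|\Big)\le Ce^{-c\sqrt L}.
\]
Take a smooth function $0\le\chi\le1$, supported in such an interval and equal to one near $E$. The $(1,L)$ block of $\chi(D_{[1,L]})G_{[1,L]}(E)$ is bounded by $\|G_{[1,L]}(E)\|$ times the above supremum. The remainder of $G_{[1,L]}(E)$ is a smooth function of $D_{[1,L]}$. By polynomial approximation its $(1,L)$ block is $O(L^{-p})$ for every $p$. With (\ref{norm}) this gives (\ref{initial}).

For $b=0$, the eigenvalue equation reads $(u(j),v(j+1))^t=A(\omega_j)(u(j-1),v(j))^t$ with
\[
A(\omega)=\begin{pmatrix}1&0\\E&1\end{pmatrix}\begin{pmatrix}-1/\omega&0\\0&-\omega\end{pmatrix}\begin{pmatrix}1&-E\\0&1\end{pmatrix}\in SL_2(\R).
\]
If $|\omega|\neq|\omega'|$, then $A(\omega)^{-1}A(\omega')$ is hyperbolic, with eigenvectors $(1,0)^t$ and $(E,1)^t$. The matrix $A(\omega)$ maps these to multiples of $(1,E)^t$ and $(0,1)^t$. So no finite set of lines is invariant, and the generated group is unbounded. Also $\E\|A(\omega_1)\|^s<\infty$.

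Consider the solution with $u(0)=0$ and $v(1)=1$. By the theorems of Furstenberg and Le Page \cite[Part~A, Chapters~II and V]{BL}, $|(u(L),v(L+1))|\ge e^{cL}$ outside an event of probability $Ce^{-cL}$. The column of $G_{[1,L]}(E)$ which belongs to the first component at the site $L$ is $-(u,v)/v(L+1)$. It follows that $|v(L+1)|^{-1}\le(1+\|G_{[1,L]}(E)\|)e^{-cL}$. The entries of the corner block are $-1/v(L+1)$ times $1$, $E/\omega_1$, $E/\omega_L$ and $E^2/(\omega_1\omega_L)$. Thus (\ref{initial}) follows from (\ref{poly}) and (\ref{norm}).
\end{proof}

\section{An Area Law for $\kappa\neq0$}\label{sec:area}

In this section we prove Theorem~\ref{correlators}(a),(b) and Theorem~\ref{main}(a). Let
\[
\Pi_h=\chi_{(-e^{-h},e^{-h})}(D_\Lambda)=\Pi_h^u\oplus\Pi_h^v .
\]
Then $\|S_\Lambda\Pi_h^v\|\le e^{-h}$ and $\|S_\Lambda^t\Pi_h^u\|\le e^{-h}$.

Let $x<y$, where we may assume that $d=y-x$ is large. Since $L(h)\le Ch$, there is a level $h_*$ with $cd\le h_*\le d$ such that $3m_1L(h)\le d$ for all $h\le h_*$. For these levels apply Proposition~\ref{prop:shell} with $m=\lfloor d/(3L(h))\rfloor$. As $hm\ge cd$ and $Q_{\cI_h}(\{x\},\{y\})\le1$, we get $\E Q_{\cI_h}(\{x\},\{y\})\le Ce^{-cd}$. Summing over the $O(\log d)$ levels and using Proposition~\ref{prop:high},
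\begin{equation}\label{split}
\mathcal Q_{xy}\le Ce^{-cd}+\E\big(\|1_x\Pi_{h_*}\|\,\|1_y\Pi_{h_*}\|\big).
\end{equation}

If $\kappa>0$, then $\|1_x\Pi_{h_*}^v\|\le e^{-h_*}\sum_k|(S_\Lambda^{-1})_{xk}|$. The left side is also at most one, so (\ref{decay}) gives $\E\|1_x\Pi_{h_*}^v\|\le Ce^{-t_1h_*}$. The same holds for $\Pi_{h_*}^u$. This proves Theorem~\ref{correlators}(a).

If $\kappa<0$, then (\ref{forward}) with $j=0$ and $v(0)=0$ gives
\[
\|1_x\Pi_{h_*}^v\|\le e^{X(0,x-1)}+e^{-h_*}\sum_{0<i<x}e^{X(i,x-1)} .
\]
Using (\ref{decay}) and reflection, we find $\E\|1_x\Pi_{h_*}\|\le C(e^{-cx}+e^{-c(n-x)}+e^{-cd})$. The same bound holds with $y$ in place of $x$. We have $n-x\ge d$, $y\ge d$ and $\max(x,n-y)\ge(n-d)/2$. The product in (\ref{split}) is at most either of its factors, so the upper bound in Theorem~\ref{correlators}(b) follows.

For the lower bound, choose $g(E)=\lambda_1/E$ on the spectrum of $D_\Lambda$. By (\ref{inverse}),
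\[
\|g(D_\Lambda)_{1n}\|\ge\frac{|(S_\Lambda^{-1})_{1n}|}{\|S_\Lambda^{-1}\|}\ge\Big(2\sum_{j=0}^{n}e^{X(0,j)}\sum_{k=0}^ne^{X(k,n)}\Big)^{-1}.
\]
By (\ref{decay}), both sums have bounded moments of order $t_1$. So the right hand side exceeds a positive constant with probability at least $1/2$.

Finally, the first bound of Lemma~\ref{lem:entropy} gives
\[
\E\sup_\psi\cE(\psi)\le\sum_{j\in\Lambda_1}\sum_{k\in\Lambda\setminus\Lambda_1}\mathcal Q_{jk}.
\]
At most $2d$ pairs in this sum have $\min(|j-k|,n-|j-k|)=d$. This proves Theorem~\ref{main}(a).

\section{The Logarithmic Law for $\kappa=0$}\label{sec:crit}

In this section we prove Theorem~\ref{main}(b). By \cite[Theorem~1.1]{AS}, this also gives Theorem~\ref{correlators}(c).

\subsection{Modes which cross a cut}

Until Section~\ref{sec:end} we consider a single cut, placed between the sites $0$ and $1$, and $\Lambda$ is any interval containing these sites. Let $P_0=1_{\le0}$, and put
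\[
p_k=\|P_0u_k\|^2,\qquad q_k=\|P_0v_k\|^2 .
\]
Let $\bar p_k=1$ if $p_k>1/2$ and $\bar p_k=0$ otherwise, and define $\bar q_k$ in the same way. The pair $(\bar p_k,\bar q_k)$ is the \emph{type} of the mode $k$. The mode \emph{crosses} if $\bar p_k\neq\bar q_k$. Its \emph{defect} is
\[
\epsilon_k=\|(P_0-\bar p_k)u_k\|+\|(P_0-\bar q_k)v_k\| .
\]
Note that
\begin{equation}\label{trivial}
\epsilon_k+|\bar p_k-\bar q_k|\le C\min\big(\|P_0\phi_k\|,\|P_0^\perp\phi_k\|\big)\le C'\|P_0\phi_k\|\,\|P_0^\perp\phi_k\| .
\end{equation}
Among the modes with $\lambda_k\in\cI_h$, let $N_h$ be the number which cross and $\cD_h$ the sum of the defects.

Let $B$ be the Brownian motion of Lemma~\ref{lem:coupling} and $\hat B(x)=-B(-x)$. For $y>0$, let $U_-(y)$ be the maximum of $B$ over the shortest interval $[-T,0]$ on which $B$ has oscillation $y$. Define $U_+(y)$ in the same way from $\hat B$. Set
\[
\Phi(y)=U_-(y)+U_+(y)-y,\qquad Z_h=\#\{\text{sign changes of }\Phi\text{ in }(h,2h)\}.
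\]
The main step is the following comparison.

\begin{proposition}\label{prop:count}
If $\Lambda$ has at least $d$ sites on each side of the cut, then
\[
\E|N_h-Z_h|+\E\cD_h\le C\big(h^{-c}+e^{-cd/h^2}\big).
\]
\end{proposition}

Its proof takes up the next three subsections.

\subsection{Confinement to a window}

We first show that only a few modes of energy below $e^{-h}$ are present on the length scale $h^2$.

\begin{lem}\label{lem:dos}
If $K\ge1$ and $J\subset\Lambda$ is an interval of length at most $Kh^2$, then $\E\|1_J\Pi_h\|_1^4\le CK^4$.
\end{lem}

\begin{proof}
By the triangle inequality and reflection, it suffices to treat $\Pi^v_h$ and $|J|\le h^2$. Let $j_0=\min J-1$ and
\[
j_{i+1}=\min\{k>j_i:\ X(j,k)>h/2\text{ for some }j\in[j_i,k)\}.
\]
The differences $j_{i+1}-j_i$ are i.i.d. They exceed $h^2$ with probability at least $c$, because (\ref{cond1}) has probability at least $c$. So the number $m$ of points $j_i<\max J$ has a geometric tail.

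On each piece $(j_i,j_{i+1}]$ use (\ref{forward}) with $j=j_i$. This writes $1_J\Pi_h^v$ as an operator of rank at most $2m$ plus an operator of norm at most $h^2e^{h/2}e^{-h}$. All singular values of $1_J\Pi_h^v$ are at most one. Hence $\|1_J\Pi_h^v\|_1\le2m+h^4e^{-h/2}$.
\end{proof}

For $K\ge1$ let $R=\lfloor Kh^2\rfloor-1$. Let $\mathcal G_K(\Lambda)$ be the event that the modes with $\lambda_k\in\cI_h$ can be divided into \emph{inner} and \emph{outer} modes such that
\begin{equation}\label{innerouter}
\max_{k\text{ inner}}\|1_{\Lambda\setminus[-R,R]}\phi_k\|\le2e^{-10h},\qquad
\sum_{k\text{ outer}}\min\big(\|1_{\le1}\phi_k\|,\|1_{\ge0}\phi_k\|\big)\le2e^{-10h}.
\end{equation}
By (\ref{trivial}), outer modes do not cross and have total defect at most $Ce^{-10h}$.

\begin{lem}\label{lem:barrier}
$\PP(\mathcal G_K(\Lambda)^c)\le Ce^{-cK}$ and $\E(N_h+\cD_h)^2\le C$.
\end{lem}

\begin{proof}
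For the first claim we may assume that $K$ is large. Let $J$ be $[-R,-1]$ or $[2,R]$. Let $a_k$ and $a_k'$ be the norms of $\phi_k$ to the left and to the right of $J$. Divide both sides into consecutive intervals of length at most $L(h)$, starting at $J$ and using full length wherever possible. Number them by $i,i'\ge0$. Apply Proposition~\ref{prop:shell} to each pair, with $m=\lfloor(|J|/L(h)+i+i')/3\rfloor$. Summing over $i$ and $i'$ shows that, outside an event of probability $Ce^{-cK}$,
\[
\sum_{\lambda_k\in\cI_h}a_ka_k'\le Ce^{-chK}.
\]
At most $4|J|$ modes have $\|1_J\phi_k\|^2\ge1/2$. For these we use $\min(a_k,a_k')\le(a_ka_k')^{1/2}$. All other modes have $\min(a_k,a_k')\le2a_ka_k'$. For large $K$ we obtain $\sum_{\lambda_k\in\cI_h}\min(a_k,a_k')\le e^{-10h}$. Call a mode inner if, for both choices of $J$, this minimum is attained on the side away from the cut. Then (\ref{innerouter}) holds.

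On $\mathcal G_K(\Lambda)$ there are at most $2\|1_{[-R,R]}\Pi_h\|_1$ inner modes, so $N_h+\cD_h\le1+6\|1_{[-R,R]}\Pi_h\|_1$. The event $\mathcal G_K(\Lambda)$ is certain once $\Lambda\subset[-R,R]$. Decompose according to the smallest $K=2^i$ for which it occurs. Lemma~\ref{lem:dos} and the Cauchy--Schwarz inequality give $\E(N_h+\cD_h)^2\le C\sum_i4^ie^{-c2^i}$.
\end{proof}

\subsection{The modes of a window}

Let $a_-$ and $a_+$ be uniformly distributed on $[Kh^2,2Kh^2]$, independent of each other and of everything else. Our window is $W=\Z\cap[-a_-,a_+]$. The extra randomness only serves to exclude near ties. Set $A_0^-=0$ and
\[
A_j^-=\max\Big\{\sum_{i=1}^j(-1)^{i+1}B(x_i):\ -a_-\le x_1\le\ldots\le x_j\le0\Big\}.
\]
Define $A_j^+$ in the same way from $\hat B$ and $a_+$. Then
\[
F_m=\max_{0\le j\le2m}\big(A_j^-+A_{2m-j}^+\big)
\]
is the largest total decrease of $B$ over $m$ non-overlapping subintervals of $[-a_-,a_+]$. Let $j(m)$ be a maximizing index. Put $f_m=F_m-F_{m-1}$ and $f_0=\infty$. The following facts are proven in Appendix~\ref{app:B}.

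\begin{lem}\label{lem:BM}
{\rm(a)} The sequence $f_m$ is non-increasing. Suppose that $f_{m+1}<y<f_m$, that $j(m)$ is unique, and that $B$ has oscillation at least $y$ on both $[-a_-,0]$ and $[0,a_+]$. Then $\Phi(y)>0$ if $j(m)$ is odd, and $\Phi(y)<0$ if $j(m)$ is even.

{\rm(b)} Indexed by the levels, $Z_h$ is a stationary ergodic sequence, with $\E Z_h=\frac13\log2$ and $\E Z_h^2<\infty$.

{\rm(c)} $\PP(f_m\ge h/2)\le CK/m$. For $j>j'\geq 0$, $y\in\R$ and $\delta>0$,
\[
\PP\big(|A_j^\pm-A_{j'}^\pm-y|\le\delta h\big)\le Cj\sqrt\delta .
\]
\end{lem}

In the next lemma and its proof, all modes are modes of $W$. We call such a mode \emph{low} if $\lambda_m<e^{-2h/3}$.

\begin{lem}\label{lem:window}
Let $1\le K\le h^{1/2000}$ and $m_0=\lceil h^{1/1000}\rceil$. Outside an event of probability $C(h^{-c}+e^{-cK})$, the following hold.

{\rm(i)} There are at most $m_0$ low modes, and each has defect at most $Ch^{-0.0095}$.

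{\rm(ii)} If two low modes have different types, or if both cross, then their singular values differ by a factor of at least $2$. No singular value is within a factor $2$ of $e^{-h}$ or $e^{-2h}$.

{\rm(iii)} Exactly $Z_h$ modes with $\lambda_m\in\cI_h$ cross.
\end{lem}

\begin{proof}
{\bf Step 1: The good event.} Put $\Delta=h^{0.95}$ and $\Theta=h^{0.97}$. We require the following.
\begin{itemize}
\item On $[-3Kh^2,3Kh^2]$ we have $|X(j,k)-B(k)+B(j)|\le\Delta$, as well as $|B(x)-B(x')|\le(1+|x-x'|)^{1/2}\log h$.
\item $B$ has oscillation at least $2h$ on both $[-Kh^2,0]$ and $[0,Kh^2]$, and $f_{m_0}<h/2$.
\item For distinct pairs $(j,i)$ and $(j',i')$ in $\{0,\ldots,2m_0\}^2$, and $y\in\{0,h,2h\}$,
\begin{equation}\label{generic}
|A_j^-+A_i^+-A_{j'}^--A_{i'}^+-y|>h^{0.98}.
\end{equation}
\end{itemize}
The families $A^-$ and $A^+$ are independent. So by Lemma~\ref{lem:BM}(c), the last condition fails with probability at most $Cm_0^5h^{-0.01}\le Ch^{-0.005}$. The first two fail with probability at most $C(h^{-c}+e^{-cK})$, by Lemmas~\ref{lem:coupling} and \ref{lem:BM}(c) and standard bounds for Brownian motion.

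By (\ref{generic}), $j(m)$ is unique for $m\le m_0$. Let $m_*<m_0$ be the largest $m$ with $f_m\ge h/2$.

\medskip
{\bf Step 2: Singular values.} Write $S_W^{-1}=V+Y$, where $V$ is upper triangular and $Y$ is strictly lower triangular. By (\ref{inverse}), $V_{jk}=\alpha_j\beta_k$ for $j\le k$, and the factors can be normalized so that
\[
\log|\alpha_j|=B(j)+O(\Delta),\qquad\log|\beta_k|=-B(k)+O(\Delta).
\]
Since $|b|<1$, (\ref{inverse}) and the bound on the increments of $B$ give $\|Y\|\le e^{O(\Delta)}$.

Consider the minor of $V$ with rows $j_1<\ldots<j_m$ and columns $k_1<\ldots<k_m$. It equals $\prod_i\alpha_{j_i}\beta_{k_i}$ if $j_1\le k_1<j_2\le k_2<\ldots<j_m\le k_m$, and it vanishes otherwise. If exactly $j$ of these $2m$ points lie to the left of the cut, then $\lceil j/2\rceil$ of them are rows and $\lfloor j/2\rfloor$ are columns.

The norm of an $m$-th exterior power agrees with the largest $m\times m$ minor up to a factor $|W|^m$. Moreover, $2m$ ordered real points can be made distinct integers, on their prescribed sides of the cut, by moving each of them by at most $2m+1$. For $m\le m_0$ and $|\theta|\le\Theta$ we therefore have
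\begin{align}
\log\|\wedge^m(e^{\theta P_0}V)\|&=\max_j\big(A_j^-+A_{2m-j}^++\theta\lceil j/2\rceil\big)+O(m_0\Delta)\notag\\
&=F_m+\theta\lceil j(m)/2\rceil+O(m_0\Delta).\label{wedge}
\end{align}
The second line uses (\ref{generic}) and $m_0\Theta<h^{0.98}$. Set $\hat q_m=\lceil j(m)/2\rceil-\lceil j(m-1)/2\rceil$. Taking differences in $m$,
\begin{equation}\label{sv}
\log\sigma_m(e^{\theta P_0}V)=f_m+\theta\hat q_m+O(m_0\Delta).
\end{equation}
The right hand side is $f_m+o(h)$, while $\|e^{\theta P_0}Y\|=e^{o(h)}$. Consequently, for $m\le m_*$, both (\ref{wedge}) and (\ref{sv}) remain true with $S_W^{-1}$ in place of $V$. Modes with $m>m_*$ are not low. The same formulas hold for $S_W^{-1}e^{\theta P_0}$, with floors instead of ceilings and corresponding integers $\hat p_m$.

\medskip
{\bf Step 3: Singular vectors.} Let $m\le m_*$ and $\xi=v_1\wedge\ldots\wedge v_m$. Since $S_W^{-1}u_k=\lambda_k^{-1}v_k$,
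\[
\|\wedge^m(e^{\theta P_0}S_W^{-1})\|\ge\|\wedge^mS_W^{-1}\|\,\|(\wedge^me^{\theta P_0})\xi\| .
\]
Here $\wedge^me^{\theta P_0}=e^{\theta\hat P}$, where $\hat P$ counts the particles to the left of the cut, and $\langle\xi,\hat P\xi\rangle=q_1+\ldots+q_m$. By Jensen's inequality, the last norm is at least $e^{\theta(q_1+\ldots+q_m)}$. Comparing with (\ref{wedge}) at $\theta=0$ and $\theta=\pm\Theta$, we find
\[
\big|q_1+\ldots+q_m-\lceil j(m)/2\rceil\big|\le Cm_0\Delta/\Theta\le Ch^{-0.019}.
\]
Hence $\hat q_m=\bar q_m$ and $\|(P_0-\bar q_m)v_m\|^2=|q_m-\bar q_m|\le Ch^{-0.019}$. The same argument applies to $u_m$ and $\hat p_m$. This proves (i). If $\iota_m\in\{0,1\}$ is the parity of $j(m)$, then
\begin{equation}\label{parity}
\bar q_m-\bar p_m=\iota_m-\iota_{m-1}.
\end{equation}

\medskip
{\bf Step 4: Separation and counting.} Let $m<m'\le m_*$ have different types. Singular values are ordered for every $\theta$. So (\ref{sv}), or its analogue with $\hat p_m$, used at $\theta=\pm\Theta$, gives $f_m-f_{m'}\ge\Theta/2$. By (\ref{parity}), successive crossing modes have different types. By (\ref{generic}), no $f_m$ with $m\le m_0$ is within $h^{0.98}$ of $h$ or $2h$. Since $-\log\lambda_m=f_m+O(m_0\Delta)$ for $m\le m_*$, (ii) follows. We also see that $\lambda_m\in\cI_h$ if and only if $h<f_m<2h$.

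For a crossing mode in this range, $f_{m-1}>f_m>f_{m+1}$. By (\ref{parity}) and Lemma~\ref{lem:BM}(a), $\Phi$ changes sign at these points $f_m$ and nowhere else in $(h,2h)$. This proves (iii).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}

Let $K=\min(h^{1/2000},d/(4h^2))$. The second moments of $N_h$, $\cD_h$ and $Z_h$ are bounded, so we may assume $K\ge1$. Then $[-R-1,R+1]\subset W\subset\Lambda$. Suppose that $\mathcal G_K(\Lambda)$, $\mathcal G_K(W)$ and the conclusions of Lemma~\ref{lem:window} all hold. This excludes an event of probability at most $C(h^{-c}+e^{-cK})$. By the Cauchy--Schwarz inequality, it suffices to show that now $N_h=Z_h$ and $\cD_h\le Ch^{-c}$. We mark the modes of $W$ by a superscript.

Let $k$ be an inner mode of $\Lambda$. Then $\|(D_W-\lambda_k)1_W\phi_k\|\le Ce^{-10h}$. So $\phi_k$ lies within $Ce^{-7h}$ of the span of those $\phi_m^W$ with $|\lambda_m^W-\lambda_k|\le e^{-3h}$. By Lemma~\ref{lem:window}(ii), all these modes have $\lambda_m^W\in\cI_h$ and share one type. Hence $k$ has this type too, and
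\[
\epsilon_k\le C\sqrt{m_0}\,h^{-0.0095}.
\]
The inner $\phi_k$ are orthonormal and lie within $Ce^{-7h}$ of a space of dimension at most $m_0$. So there are at most $2m_0$ of them. Including the outer modes, we get $\cD_h\le Ch^{-0.008}$.

If $k$ crosses, the above span is generated by a single crossing mode $m$ of $W$. The map $k\mapsto m$ is injective by orthogonality. It remains to show that it is onto.

Let $m$ be a crossing mode of $W$ with $\lambda_m^W\in\cI_h$. We have the identity
\[
\lambda_m^W(p_m^W-q_m^W)=\langle u_m^W,[P_0,S_W]v_m^W\rangle=u_m^W(0)v_m^W(1)-b\,u_m^W(1)v_m^W(0).
\]
It implies $|\phi_m^W(0)|+|\phi_m^W(1)|\ge ce^{-h}$. The mode $m$ is inner for $W$, so $\|(D_\Lambda-\lambda_m^W)\phi_m^W\|\le Ce^{-10h}$. Thus $\phi_m^W$ lies within $Ce^{-7h}$ of the span of those $\phi_k$ with $|\lambda_k-\lambda_m^W|\le e^{-3h}$. All of them have $\lambda_k\in\cI_h$. If they were all outer, (\ref{innerouter}) would give $|\phi_m^W(0)|+|\phi_m^W(1)|\le Ce^{-7h}$, a contradiction. So one of them is inner, and it is mapped to $m$. By Lemma~\ref{lem:window}(iii), $N_h=Z_h$. \qed

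\subsection{Proof of Theorem~\ref{main}(b)}\label{sec:end}

We return to $\Lambda=[1,n]$. By reflection we may assume $\ell_-\le\ell_+$. Write $P=P_+-P_-$, with $P_-=1_{<r}$ and $P_+=1_{<r+\ell}$. Quantities which belong to these two cuts get a superscript $\pm$. Each cut has at least $\ell_\pm-1$ sites on either side.

Let $h_\pm$ be the smallest level with $h_\pm^2\ge\ell_\pm$. Let $\chi=0$ if $\ell_+=\ell$, and $\chi=1$ otherwise. In Lemma~\ref{lem:entropy} we choose
\[
\tilde p_k=\begin{cases}\bar p_k^+-\bar p_k^-&\text{if }\lambda_k\ge e^{-h_-},\\ \bar p_k^+&\text{if }e^{-h_+}\le\lambda_k<e^{-h_-},\\ \chi&\text{if }\lambda_k<e^{-h_+},\end{cases}
\]
and likewise $\tilde q_k$. These numbers lie in $\{0,1\}$ because $P_-\le P_+$. We have
\begin{equation}\label{final}
\|P-\tilde P\|_1\le\sum_\pm\sum_{\lambda_k\ge e^{-h_\pm}}\epsilon_k^\pm+\|P_-(\Pi_{h_-}-\Pi_{h_+})\|_1+\|(P-\chi)\Pi_{h_+}\|_1 .
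\end{equation}

By (\ref{trivial}) and Proposition~\ref{prop:high}, the modes with $\lambda_k\ge e^{-h_0}$ have a total defect and a number of crossings which are bounded in expectation. The levels $h<h_\pm$ form a geometric progression with $h^2<\ell_\pm$. So Proposition~\ref{prop:count} gives
\begin{equation}\label{summed}
\sum_{h<h_\pm}\big(\E|N_h^\pm-Z_h^\pm|+\E\cD_h^\pm\big)\le C .
\end{equation}
This bounds the double sum in (\ref{final}).

The next term in (\ref{final}) vanishes unless $\ell_-<\ell_+$. In that case $\ell_-=r$, and $P_-$ is supported on at most $h_-^2$ sites. In the last term, $P-\chi$ is supported on at most two intervals of length at most $h_+^2$. By Lemma~\ref{lem:dos}, both terms have bounded expectation. Lemma~\ref{lem:entropy} now yields the first bound in (\ref{loglaw}).

It remains to evaluate $\cN$. Apart from the modes with $\lambda_k\ge e^{-h_0}$, it differs from $\sum_\pm\sum_{h<h_\pm}N_h^\pm$ by at most twice the number of modes with $\lambda_k\ge e^{-h_-}$ which cross both cuts. Fix $h<h_-$, and consider the event $\mathcal G_K(\Lambda)$ for the left cut, with $K=\ell/h^2$. On this event a mode in $\cI_h$ which crosses the left cut is inner, so it does not cross the right cut. By Lemma~\ref{lem:barrier}, the expected number of modes in $\cI_h$ crossing both cuts is at most $Ce^{-c\ell/h^2}$. This is summable over $h<h_-$. With (\ref{summed}) we conclude that
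\[
\E\Big|\cN-\sum_\pm\sum_{h<h_\pm}Z_h^\pm\Big|\le C .
\]
The number of levels below $h_\pm$ is $(\log\ell_\pm)/(2\log2)+O(1)$, and $\E Z_h^\pm=\frac13\log2$. This proves the second bound in (\ref{loglaw}). Finally, (\ref{lln}) follows from Lemma~\ref{lem:BM}(b) and the $L^1$ ergodic theorem, applied to each cut separately. \qed

\appendix

\section{The A Priori Bound for the Green Function}\label{app:A}

Here we prove Lemma~\ref{lem:apriori}. Label $\Omega=\{1,\ldots,5\}$. By the Schur complement formula, $1_\Omega G_I(z)1_\Omega$ is the inverse of a $10\times10$ matrix. This matrix is $D_\Omega-z$, with the first and last diagonal blocks replaced by $\omega_1\sigma^X+\mathsf K_-$ and $\omega_5\sigma^X+\mathsf K_+$. The complex symmetric matrices $\mathsf K_\pm$ depend only on variables outside $\Omega$. Explicitly,
\[
\mathsf K_-=-z-\tau^t\mathsf g\tau=:\begin{pmatrix}p&w\\w&q\end{pmatrix},
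\]
where $\mathsf g$ is the last diagonal block of the Green function of the part of $I$ to the left of $\Omega$. If that part is empty, $\mathsf g=0$. For real $z$, the block $\mathsf g$ exists almost surely.

The determinant of the $4\times4$ submatrix which belongs to the sites $1$ and $2$ is
\[
f_-(\omega_1,\omega_2)=(z^2-\omega_2^2)\big(pq-(w+\omega_1)^2\big)+z(q+b^2p)-2b\,\omega_2(w+\omega_1)+b^2 .
\]
The coefficients of $\omega_1^2\omega_2^2$, $\omega_1\omega_2^2$ and $\omega_2^2$ are $1$, $2w$ and $-\det\mathsf K_-$. Together with the constant coefficient, they give
\[
\max(1,|w|,|\det\mathsf K_-|)\le\|f_-\|,\qquad|pq|\le2\|f_-\|^2,\qquad|q+b^2p|\le C\|f_-\|/|z| .
\]
The numbers $q$ and $b^2p$ are the roots of $x^2-(q+b^2p)x+b^2pq$, so both are bounded by $C\|f_-\|/|z|$. If $b=0$, then $p=-z$. In all cases every minor of $\mathsf K_-$, including the empty one, is bounded by $C\|f_-\|/|z|$. By reflection, the same holds for $\mathsf K_+$ and the corresponding polynomial $f_+(\omega_5,\omega_4)$.

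Let $f$ be the full determinant. Its coefficient of $\omega_3^2$ is $-f_-f_+$, so $\|f\|\ge\|f_-\|\|f_+\|$. Each cofactor is a linear combination, with bounded coefficients, of products of a minor of $\mathsf K_-$ and a minor of $\mathsf K_+$. Cramer's rule therefore gives
\[
\|1_\Omega G_I(z)1_\Omega\|\le C|z|^{-2}\,\|f\|/|f| ,
\]
and the lemma follows from (\ref{poly}). \qed

\section{Alternating Sums of Brownian Motion}\label{app:B}

Here we prove Lemma~\ref{lem:BM}.

\medskip
{\bf Part (a).} Take optimal configurations of $2m+2$ and of $2m-2$ points, and run through their points from left to right. The difference of the two counts goes from $0$ to $4$ in unit steps, so at some moment it equals $2$. Exchanging the remaining points at that moment preserves all signs and produces two configurations of $2m$ points. Thus $F_{m+1}+F_{m-1}\le2F_m$.

Next we claim that
\begin{equation}\label{onesided}
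\max_{j\text{ odd}}\big(A_j^\pm-jy/2\big)-\max_{j\text{ even}}\big(A_j^\pm-jy/2\big)=U_\pm(y)-y/2 .
\end{equation}
It suffices to consider the minus sign. Subtract the constant $U_-(y)-y/2$ from $B$. This leaves the even sums unchanged and lowers the odd sums by that constant. So we must show that the two maxima agree for the new path.

On the interval $[-T,0]$ which defines $U_-(y)$, the new path stays in $[-y/2,y/2]$ and attains both ends. A point in this interval contributes at most zero once the penalty $y/2$ is subtracted. So all such points can be deleted without loss. After that, one point with contribution zero can be appended, whichever sign is required. This changes the parity and proves (\ref{onesided}).

Add the two identities (\ref{onesided}). They show that $\Phi(y)$ is the maximum of $A_j^-+A_i^+-(i+j)y/2$ over odd $i,j$, minus its maximum over even $i,j$. If $f_{m+1}<y<f_m$, the maximum over all pairs with $i+j$ even is attained only at $(j,i)=(j(m),2m-j(m))$. This gives the sign of $\Phi(y)$.

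\medskip
{\bf Part (b).} The scaling $B(x)\mapsto B(4x)/2$ preserves Wiener measure and is mixing. This gives stationarity and ergodicity.

The functions $U_\pm$ are independent, continuous and piecewise linear. Their slope is $1$ while the oscillation grows through new maxima, and $0$ while it grows through new minima. Suppose the path is at a new extremum and has oscillation $y\in[h,2h]$. With probability $y/(2h)\ge1/2$, the oscillation reaches $2h$ before the path returns to the opposite extremum. So the number of linear pieces in $[h,2h]$ has a geometric tail. Therefore $Z_h$ has one as well.

For $0<x<y$, we have $U_\pm(y)\ge x$ exactly if the path hits $x$ before $x-y$. Thus $U_\pm(y)$ is uniform on $(0,y)$. For a smooth function $\varphi$, differentiate $\E\varphi(U_\pm(y))=\int_0^1\varphi(xy)\,dx$ in $y$. This shows, for almost every $y$,
\[
\PP\big(U_\pm(y)\in dx,\ U_\pm'(y)=1\big)=\frac{x\,dx}{y^2},\qquad
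\PP\big(U_\pm(y)\in dx,\ U_\pm'(y)=0\big)=\frac{(y-x)\,dx}{y^2}.
\]
Also $|\Phi'|=1$ if $U_-'=U_+'$, and $\Phi'=0$ otherwise.

By independence, $\Phi$ is almost surely non-zero at $h$, at $2h$, and at all corners of $U_\pm$ in between. Hence $(2\delta)^{-1}\int_h^{2h}|\Phi'|1_{\{|\Phi|<\delta\}}\,dy$ converges to $Z_h$ as $\delta\to0$. It is dominated by the number of linear pieces of $\Phi$. Taking expectations,
\[
\E Z_h=\int_h^{2h}2\int_0^y\frac{x}{y^2}\cdot\frac{y-x}{y^2}\,dx\,dy=\int_h^{2h}\frac{dy}{3y}=\frac{\log2}{3}.
\]

\medskip
{\bf Part (c).} If $f_m\ge h/2$, then $B$ decreases by at least $h/2$ on each of the $m$ optimal intervals. Otherwise, deleting one of them would give $F_{m-1}>F_m-h/2$. Consider the successive times at which $B$ has moved by $h/5$. Each of the $m$ intervals contains such a time in its interior, and the expected number of these times in the window is at most $CK$. This gives the first bound.

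For the second, let $\mathsf B$ be a standard Brownian motion. Let $\mathsf a_j(T)$ be the maximum of $\sum_{i\le j}(-1)^{i+1}\mathsf B(x_i)$ over $0\le x_1\le\ldots\le x_j\le T$. This is a continuous, adapted, non-decreasing process. Let $\mathsf A_j(T)=\mathsf a_j(T)-1_{\{j\text{ odd}\}}\mathsf B(T)$. Reading the window from its outer end and rescaling, we see that $(A_j^\pm)_j$ has the distribution of $(\varsigma\sqrt{a_\pm}\,\mathsf A_j(1))_j$, with $a_\pm$ independent of $\mathsf B$.

The process $Y=\mathsf A_j-\mathsf A_{j-1}=\mathsf a_j-\mathsf a_{j-1}\pm\mathsf B$ is non-negative, because a point can be added at the end of the interval. Let $\varphi''=1_{[0,\delta]}$ and $\varphi(0)=\varphi'(0)=0$, so that $0\le\varphi'\le\delta$. The It\^o--Tanaka formula for $\varphi(Y)$ gives
\[
\frac12\int_0^1\PP(Y(T)\le\delta)\,dT\le\delta\,\E Y(1)+\delta\,\E\mathsf a_{j-1}(1)\le Cj\delta .
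\]
Since $Y(T)$ has the distribution of $\sqrt T\,Y(1)$, it follows that $\PP(Y(1)\le\delta)\le Cj\delta$.

For $j'<j$ we have $\mathsf A_j(1)-\mathsf A_{j'}(1)\ge Y(1)$. So this difference exceeds $\sqrt\delta$ outside an event of probability $Cj\sqrt\delta$. When it does, the inequality in (c) confines $\sqrt{a_\pm}/h$ to an interval of length $C\sqrt\delta$. The density of $\sqrt{a_\pm}/h$ is at most $3$, which completes the proof. \qed

\end{document}
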